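# A Sinai billiard is determined by its symbolic dynamics

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a smooth Sinai billiard with finite horizon is determined up to similarity by the sequences of scatterers that its trajectories can hit. The itinerary of one dense orbit suffices, and so do the itineraries of the periodic orbits, without their lengths. This answers, for smooth tables, two questions of Finamore and Leguil, and gives marked length spectrum rigidity. We also prove that every topological conjugacy between two such billiard maps is induced by a similarity.

## 1. Introduction

A *Sinai table* $Q$ is a flat torus $\mathbb R^2/L$ minus the interiors of finitely many disjoint closed convex scatterers. Throughout, the boundaries are $C^\infty$ with positive curvature, and the horizon is finite: every line meets the interior of a scatterer.

Choose a basis of $L$ and label the lifted scatterers by $\mathbb Z^2\times\{1,\dots,k\}$. The *itinerary* of a trajectory is the sequence of labels it hits, modulo translation. A trajectory is *regular* if it has no tangency. The *language* of $Q$ is the set of finite words in the itineraries of regular trajectories.

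### Previous results

Bobok and Troubetzkoy [BT] showed that the combinatorial order of the footpoints of a generic orbit determines a rational polygon. Duchin, Erlandsson, Leininger and Sadanand [DELS] showed that the set of itineraries determines any simply connected polygon. Both results are up to similarity, or up to an affine map for right-angled tables.

For dispersing tables, the known results use lengths. De Simoi, Kaloshin and Leguil [DKL] proved marked length spectrum determination for a class of analytic open billiards with symmetries. Florio and Leguil [FlL] obtained smooth conjugacies of open billiards from length data.

The best result for Sinai tables is due to Finamore and Leguil [FL]. A $C^3$ table with finite horizon is determined by its *enriched* marked length spectrum. This includes the lengths of closed curves that glide along the scatterers and are not billiard orbits. They ask two questions:

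1. Does the set of realisable itineraries determine the table?
2. Does the marked length spectrum of the actual periodic orbits determine it?

### New results

A *topological conjugacy* is a homeomorphism $h$ of collision spaces with $hT_1=T_2h$ on an open dense set, where $T_i$ are the collision maps.

**Theorem.** *Let $Q_1,Q_2$ be Sinai tables.*

**(A)** *If they have the same language, a similarity of the plane carries each lifted scatterer of $Q_1$ to the one of $Q_2$ with the same label. If the lattices and their bases coincide, this similarity is a translation.*

**(B)** *Every topological conjugacy between their collision maps is induced by a similarity.*

**Corollary.** *Each of the following determines a Sinai table up to similarity:*

1. *the set of all itineraries;*
2. *the set of itineraries of periodic orbits, and hence also the ordinary marked length spectrum;*
3. *the itinerary of one regular orbit that is dense in the collision space.*

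No genericity, symmetry or analyticity is assumed. We do not treat $C^3$ boundaries or infinite horizon. Part (B) is the dispersing analogue of Guillemin's conjugacy question for convex tables [KaS].

### Method

We follow the scheme of [BT]: the order of footpoints yields a conjugacy, the conjugacy transports the invariant measure, and the measure and the crossings of chords recover the geometry.

Here the relevant footpoints are those of tangent trajectories, whose order is visible in the language. These trajectories form the "pruning front" studied in [H]. In [BT] the measure is transported by unique ergodicity, which fails for Sinai billiards. Its replacement is our main new step. Section 6 shows that the past and the future of a tangency define incommensurable structures on the boundary. Section 7 shows that a homeomorphism respecting both must preserve the measure.

The use of maps close to the identity in Section 7 is inspired by rigidity theorems for non-discrete pseudogroups [N]. The passage from the measure to the geometry adapts Otal's argument [O] on the doubled table, as [FL] also does.

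## 2. Preliminaries

### 2.1 Standard facts

Let $M=\partial Q\times[-\pi/2,\pi/2]$, with coordinates $(r,\varphi)$. The collision map $T$ counts tangencies as collisions. It preserves $\Omega=\cos\varphi\,dr\wedge d\varphi$. Let $\mu$ be the corresponding probability measure. Write $\kappa$ for curvature and $\tau$ for flight length.

An *unstable curve* is a Lipschitz graph with slopes in $[\kappa_{\min},\kappa_{\max}+1/\tau_{\min}]$. *Stable curves* have the opposite slopes. These represent divergent and convergent beams. We measure an unstable curve $W$ by the total variation $|W|$ of its outgoing direction, which is comparable to its length.

Let $\delta(x)$ be the minimum of $\cos\varphi(x)$, $\cos\varphi(Tx)$, and the distance from the flight of $x$ to the other scatterers. For $S=\partial M\cup T^{-1}\partial M$ we have $c\delta^2\le\operatorname{dist}(\cdot,S)\le C\delta$. With $p$ as in (F3) below, call $x$ *$K$-tame* if
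$$\delta(T^kx)\ge K^{-1}(k+1)^{-p}\qquad(k\ge0).$$

We use the following facts. See [CM, Chapters 2–6] unless another source is given. The shape of the lattice plays no role in their proofs.

**(F1)** Smooth branches of $T$ preserve unstable curves and expand $|\cdot|$ by a factor $1+J$, where $J\asymp1/\cos\varphi(Tx)$. On the ball of radius $c\delta(x)^2$ about $x$, each derivative of $T$ and of its local inverse is bounded by a power of $C/\delta(x)$.

**(F2)** The singular sets of $T^{-n}$ and $T^n$ consist of $\partial M$ and finitely many smooth unstable, respectively stable, curves. Each curve continues monotonically within that set to both components of $\partial M$. Each family is dense as $n\to\infty$. At most $Cn$ of these curves meet at a point (Bunimovich; see [C]). Only finitely many orbit segments of bounded length join two tangencies.

**(F3)** The measure $\mu$ is ergodic, and its entropy equals its positive Lyapunov exponent $\chi$. Stable and unstable manifolds exist almost everywhere and are absolutely continuous. By the growth lemma, there are $p,\gamma>0$ such that the points of a smooth unstable curve that are not $K$-tame have length at most $CK^{-\gamma}$. This is uniform for curves of bounded curvature in a compact subset of $\operatorname{int}M$. A $K$-tame point has a stable manifold extending at least $cK^{-C}$ on both sides and consisting of $2K$-tame points.

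**(F4)** [BD, Theorem 1.1 with $t=1$] Among invariant probability measures carried by regular orbits, $\mu$ is the only one whose entropy is at least its mean positive Lyapunov exponent.

**(F5)** Allow each tangency to be recorded in an itinerary or omitted. Two trajectories whose itineraries agree on $[-n,n]$ are $Ce^{-cn}$-close at time $0$. Two trajectories with the same future itinerary converge without crossing. If they are also close, they are joined by a stable manifold whose interior points have regular futures.

We recall the reason for (F5). If $\alpha_k,\theta_k$ are the normal and outgoing directions, reflection gives $\Delta\theta_k+\Delta\theta_{k-1}=2\Delta\alpha_k$. A pair with $\Delta\alpha_k\Delta\theta_k\ge0$ keeps this property and separates exponentially in the future. Every other pair separates exponentially in the past. For the last assertion, interpolate at time $n$ by a convergent beam, pull back, and let $n\to\infty$. No scatterer fits between the two trajectories.

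In particular, trajectories with a common future form a monotone graph. Near an interior point of a stable manifold, they all lie on that manifold.

### 2.2 Local estimates

Let $W(s)$ be a smooth unstable curve with $|dr/ds|\asymp1$. Suppose $x=W(0)$ has a regular future, and put
$$x_n=T^nx,\qquad \Lambda_n=\Big|\frac{d}{ds}r(T^nW(s))\Big|_{s=0},\qquad K_n=\max_{1\le j\le n}\frac{j^{-p}}{\delta(x_{n-j})}.$$
Then $K_k\le(n-k+1)^pK_n$ for $k\le n$. If $x$ is $K$-tame, then $K_n\le Kn^p$. We write $P_n$ for any bound of the form $CK_n^C$.

The following graph-transform estimates are of the usual Pesin type [KS]. They hold for any fixed $p$, uniformly over smoothly bounded families of curves.

**Lemma 1.**

**(a)** *The curve $T^nW$ contains a graph $\varphi=g_n(r)$ over the interval of radius $\rho(K_n)=cK_n^{-C}$ about $r(x_n)$, called the window. Let $s=U_n(r)$ be the original parameter. On the window, $\frac12\le\Lambda_n|U_n'|\le2$, and the first five derivatives of $g_n$ and $\Lambda_nU_n$ are at most $P_n$.*

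**(b)** *Suppose $x$ is $K$-tame. Let a second curve $\tilde W$ pass through a point $\tilde x=\tilde W(0)$ of the stable manifold of $x$, within $cK^{-C}$ of $x$. Put $e_n=\tilde g_n-g_n$. Then $\|e_n\|_{C^4}\le P_n/\Lambda_n$. Uniformly on the windows,*
$$|e_n|\cos\varphi/|U_n'|\longrightarrow\eta,\qquad \eta\asymp|x-\tilde x|\cos\varphi(x).$$
*The signed ratio $\pm\Lambda_n/\tilde\Lambda_n$ converges to a number $\beta$, with error $O_K(n^C/\Lambda_n)$. We have $|\beta|\asymp_K1$, and $\beta>0$ if the curves are oriented alike. The bounds for $\eta$ and $|\beta|$ use only the two points and their tangent vectors.*

**(c)** *In (b), suppose $T^nW(u)$ and $T^n\tilde W(\tilde u)$ lie in the windows, at distance $d$ from each other. Put $\ell=\Lambda_n|u|$. Whenever the error term is small,*
$$\tilde u=\beta u\Big(1+O_K\big(n^C(\ell+(d+\Lambda_n^{-1})/\ell)\big)\Big).\tag{1}$$
*In particular, the local stable holonomy $F$ from $W$ to $\tilde W$ satisfies $F(u)=\beta u+O_K(|u|^{6/5})$ on its domain.*

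*Proof.* (a) A window pulls back in $j$ steps to an arc of length at most $Ce^{-cj}\rho(K_n)$. This is smaller than any required fixed power of $\delta(x_{n-j})$, so (F1) applies at each step. In the chain rule, the step $j$ units in the past contributes at most $P_nj^Ce^{-cj}$. Summing gives the bounds.

(b) Let $u_k$ be the map $T^{-1}$ from the graph of $g_{k+1}$ to that of $g_k$, in the coordinate $r$. Apply the mean value formula in $\varphi$ to $\varphi\circ T-\tilde g_{k+1}(r\circ T)$. This gives
$$e_{k+1}=a_k\cdot(e_k\circ u_k),$$
where $a_k^{\pm1}$ and their derivatives are bounded by $P_{k+1}$.

Since $T$ preserves $\Omega$, one step multiplies $|e_k|\cos\varphi/|U_k'|$ by $1+O(P_{k+1}|e_k|)$. These errors are summable along a tame orbit. This gives $\eta$, and bounds the product of the $a_k$ at $x_n$ by $P_n/\Lambda_n$. The logarithm of this product has derivatives at most $P_n$, as in (a). The $C^4$ bound and the uniform convergence follow.

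The logarithms of the two one-step expansion factors differ by at most $P_{k+1}/\Lambda_k$. Summing over $k\ge n$ gives the convergence to $\beta$. Exponential contraction of distances and of the unstable cone already suffices to bound $\eta$ and $|\beta|$.

(c) Formula (1) follows from (b) and Taylor's formula for $U_n$ and $\tilde U_n$. For the holonomy, take the last $n$ with $\ell\le|u|^{1/4}$. Then $n=O(\log(1/|u|))$ and $\ell\ge c_Kn^{-C}|u|^{1/4}$. By induction on time, the stable segment continues to join the two graphs. Hence $d\le P_n/\Lambda_n$, and (1) applies. ∎

### 2.3 Tangent trajectories

A *tangent arc* is a short family $z(s)$, $s\in I$, of oriented lines tangent to a scatterer $O$, whose preceding and following collisions are not tangencies. The parameter $s$ is the direction angle. It increases as the line turns towards $O$, so that the footpoint advances.

Let $\Gamma_+(s)$ be the collision after the tangency, and $\Gamma_-(s)$ the corresponding collision of the reversed line $-z(s)$. Both are smooth unstable curves. The following asymmetry will be essential:
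$$\text{as $s$ increases, $z(s)$ turns towards $O$, and $-z(s)$ turns away from $O$.}\tag{2}$$

**Lemma 2.** *Suppose a nearby trajectory has the future itinerary of $z(s)$ and the past itinerary of $z(\tilde s)$, with $O$ recorded or omitted. Then $s\le\tilde s$.*

*Conversely, suppose $\Gamma_+(s)$ and $\Gamma_-(\tilde s)$ are $K$-tame and $\tilde s-s>0$ is small in terms of $K$. Then such a trajectory exists, and it misses $O$ by a distance comparable to $\tilde s-s$.*

*Proof.* Place $O$ below the lines, so that $z(s)$ has inclination $-s$. A trajectory omitting $O$ lies above both tangent lines by (F5). It converges to $z(s)$ and diverges from $z(\tilde s)$. Its inclination is therefore at most $-s$ and at least $-\tilde s$.

Now suppose it hits $O$ at the footpoint of $z(s')$. If $s'<s$, it would diverge from $z(s)$. So $s\le s'$, and likewise $s'\le\tilde s$.

For the converse, view the stable manifold of $z(s)$ and the unstable manifold of $z(\tilde s)$ as curves in the space of lines, ignoring $O$. They have definite size. They are uniformly transverse to each other and to the curve of tangent lines. So they meet at distance comparable to $\tilde s-s$ from that curve. The comparison of inclinations shows that the resulting line passes above $O$. ∎

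For almost every $a\in I$, both $\Gamma_\pm(a)$ are tame. By absolute continuity, they are also forward asymptotic to points that are Birkhoff generic for any prescribed countable family of integrable functions.

Fix a sign, and compute $\Lambda_n,K_n$ for $\Gamma_\pm$ at $a$. Given $\varepsilon$, let $n$ be the last time with $\varepsilon\Lambda_n\le\rho(K)/4$. Call the scale $\varepsilon$ *$K$-good* if $K_n,K_{n+1}\le K$. At such scales the curves
$$t\longmapsto T^n\Gamma_\pm(a+\varepsilon t),\qquad |t|\le1,$$
lie in a $C^4$-compact family of immersed unstable curves depending only on $K$.

For almost every $a$, the lower density of $K$-good scales, in the variable $\log(1/\varepsilon)$, is at least a number that is independent of $a$ and tends to $1$ as $K\to\infty$. This follows from Birkhoff's theorem, since the logarithm of the expansion factor is integrable.

## 3. From the language to a conjugacy

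**Proposition 3.** *Tables with the same language are topologically conjugate by a map preserving itineraries.*

*Proof.* Let $\Sigma$ be the common closure of the regular itineraries. By (F5) there are continuous surjections $\pi_i:\Sigma\to M_i$. The trajectory of $\pi_i\omega$ follows $\omega$, possibly with unrecorded tangencies. Define $h=\pi_2\pi_1^{-1}$ on the regular points of $M_1$. Let $\hat\mu$ be the lift of $\mu_1$ to $\Sigma$. It is ergodic and has full support.

*Step 1: for $\hat\mu$-almost every $\omega$, the point $\pi_2\omega$ is regular and is interior to a stable and an unstable manifold.*

Suppose tangencies occurred with positive probability. By recurrence, the trajectory would have infinitely many. There are only countably many such trajectories. By ergodicity and recurrence, almost every $\omega$ would then give the same periodic trajectory, contradicting full support.

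So $\pi_2$ is injective on a set of full measure. The conditional measures of $\hat\mu$ given the future are non-atomic, hence so are their images. By (F5), each image lives on a monotone graph, so almost every point of it is accumulated from both sides. The last assertion of (F5) gives the stable manifold. The unstable case is symmetric.

*Step 2: the order of tangent footpoints is preserved on a set of positive measure.*

Take a tangent arc in $Q_1$. Discard the countably many $s$ for which there is a second tangency. Let $\omega(s)$ be the itinerary of $z(s)$ with the tangency omitted, and let $y(s)=\pi_2\omega(s)$.

For almost every $s$, the future of $\omega(s)$ eventually agrees with that of a $\hat\mu$-generic sequence. By Step 1, recurrence and (F5), some forward iterate of $y(s)$ is interior to a stable manifold. The same holds for the past. In particular, $y(s)$ has finitely many tangencies, and finitely many itineraries.

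Suppose $y(s)$ were regular for uncountably many of these $s$. Then uncountably many $y(s)$ would have stable and unstable manifolds of a common size on both sides. For two close parameters, we could join either past to the other future. Both spliced sequences would lie in $\Sigma$, contradicting Lemma 2 in $Q_1$.

Thus $y(s)$ has exactly one tangency for almost every $s$. Choose a set $E$ of positive measure and small diameter on which:

- $\Gamma_\pm(s)$ are uniformly tame;
- the tangency of $y(s)$ has a fixed position in the itinerary, and lies in a fixed tangent arc of $Q_2$, with parameter $f(s)$;
- the itineraries agree on a long block containing both tangency positions.

For $s<\tilde s$ in $E$, Lemma 2 in $Q_1$ gives a spliced sequence in $\Sigma$. Lemma 2 in $Q_2$ then gives $f(s)\le f(\tilde s)$.

*Step 3: $h$ is monotone along typical unstable manifolds.*

Divergent trajectories keep their order while they share an itinerary. So, for large $n$, the table-2 collisions corresponding to $E$ are monotonically ordered along each smooth piece of $T_1^n\Gamma_+$.

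Take a generic density point $s_0$ of $E$. For almost every $x$ whose past is $K$-tame, there are times $n_j\to\infty$ with $T_1^{n_j}\Gamma_+(s_0)\to x$ and $K_{n_j}\le2K$. The windows converge to an arc of the unstable manifold of $x$, of radius $\rho(2K)$. The images of $E$ become dense in the windows. Itineraries are continuous at regular points, so $h$ is monotone on the regular points of this arc.

*Step 4: the two itineraries of a trajectory with one tangency give the same trajectory in $Q_2$.*

By continuity it suffices to treat almost every tangent trajectory. Let $q$ be the collision before its tangency. By absolute continuity, we may assume that $q$ is interior to the unstable manifold of a point $x$ with two properties. First, Step 3 applies to $T_1^{-n}x$, with a fixed $K$, for infinitely many $n$. Second, no trajectory backward asymptotic to $x$ has two tangencies.

The two itineraries $\omega^\pm$ are the one-sided limits at $q$ along this manifold. Suppose their trajectories in $Q_2$ differ. At some past time they are joined by an unstable manifold $V$, by (F5).

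Take $n$ much larger, as above. The itineraries of the regular points of $V$ give trajectories in $Q_1$ which at time $-n$ lie on the arc of Step 3. All but countably many of these are regular. Each regular one lies on one side of $T_1^{-n}q$, yet its $h$-image lies strictly between the two one-sided limits. This contradicts monotonicity.

*Step 5: continuity.*

Fix $x\in M_1$ and $n$. The singular curves of $T_1^{\pm n}$ divide a small neighbourhood of $x$ into at most $Cn$ sectors. By (F5), the image of each sector has diameter at most $Ce^{-cn}$. By Step 4, the closures of the images of adjacent sectors meet. So the oscillation of $h$ at $x$ is at most $Cne^{-cn}$ for every $n$.

Hence $h$ extends continuously, with $h\pi_1=\pi_2$. Exchanging the tables gives its continuous inverse. ∎

It remains to prove (B). From now on, $h$ is any topological conjugacy.

## 4. Crossings, and recovery of the table from the measure

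The closure of the graph of $T$ over $M\setminus S$ contains every pair $(x,Tx)$. It contains only pairs of collisions on a common straight segment in $Q$. Both $h$ and $h^{-1}$ preserve this closure, and they preserve $\partial M$. So they preserve consecutive collisions: $hT_1=T_2h$ everywhere. In particular, $h$ preserves all the singular sets.

Let $Y_i$ be the double of $Q_i$ along its boundary. It has genus at least two. Its universal cover $X_i$ is a Gromov hyperbolic CAT(0) plane (see [FL]). The curvature is the measure $-2\kappa\,dr$ on the lifts of the boundary, which we call *walls*. Regular trajectories, changing sheet at each collision, lift to geodesics. We call these *regular geodesics*.

**Lemma 4.** *The map $h$ induces an equivariant bijection of regular geodesics, compatible with a homeomorphism $\partial X_1\to\partial X_2$. It preserves crossing and commutes with time reversal.*

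*Proof.* To an interior unit vector of $Q_1$, assign all unit vectors along the corresponding closed flight of $Q_2$. To a boundary vector, assign the single vector prescribed by $h$ and reflection. This assignment has interval values, and it is lower semicontinuous because $h$ is continuous. A partition of unity, as in Michael's selection theorem, gives a continuous selection $H:Q_1\times S^1\to Q_2\times S^1$.

The same construction for $h^{-1}$ gives an inverse up to a homotopy along flights, fixed on the boundary. Doubling gives a homotopy equivalence of the unit tangent bundles of $Y_1$ and $Y_2$. The fibre generates the centre of each fundamental group. We therefore obtain an isomorphism $\pi_1Y_1\to\pi_1Y_2$, and hence a boundary homeomorphism.

The lift of $H$ takes each regular geodesic to its counterpart, and wall crossings to wall crossings. By cocompactness, it is compatible with the boundary homeomorphism.

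Two regular geodesics cross exactly when their endpoints link. A regular geodesic is determined by its endpoints, since no flat strip crosses a wall, and it meets each wall at most once. These facts give the last two assertions. ∎

**Proposition 5.** *If $h_*\mu_1=\mu_2$, then $h$ is induced by a similarity.*

*Proof.* Rescale $Q_2$ so that $h$ preserves $|\Omega|$. By Lemma 4, it preserves the product measure on crossing pairs of geodesics, modulo the deck group. This measure is proportional to $\sin\theta\,d\theta\,dv$. Here $\theta$ is the crossing angle and $dv$ is normalised volume on the unit tangent bundle.

Let $\theta'(v,\theta)$ be the angle of the image pair, and let $\Theta(\theta)=\int\theta'(v,\theta)\,dv$. The angle $\theta'$ is continuous at regular pairs, so $\Theta$ is continuous on $(0,\pi)$. Time reversal gives $\Theta(\pi-\theta)=\pi-\Theta(\theta)$.

Three concurrent geodesics map to a triangle with angle sum at most $\pi$. Hence $\Theta$ is superadditive, and in particular nondecreasing. For convex $\psi$, Jensen's inequality gives
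$$\int_0^\pi\psi(\Theta(\theta))\sin\theta\,d\theta\le\int_0^\pi\psi(\theta)\sin\theta\,d\theta .$$

Suppose $\Theta(\theta)<\theta$ for all small $\theta$, and let $a$ be the first positive fixed point. Then $\psi(\theta)=\max(a-\theta,0)$ violates this inequality. So $\Theta(\theta)\ge\theta$ for arbitrarily small $\theta$. Superadditivity gives $\Theta\ge\mathrm{id}$, and symmetry gives $\Theta=\mathrm{id}$. Equality in Jensen's inequality for $\psi(\theta)=\theta^2$ shows that $\theta'=\theta$ almost everywhere. By continuity this holds for all regular crossing pairs.

Take regular points $(r,\varphi_1)$ and $(r,\varphi_2)$, with images $(r_j',\varphi_j')$. Apply Gauss–Bonnet to the triangle formed by the two image geodesics and their common wall. It gives
$$|\varphi_1-\varphi_2|+\kappa_{\min}|r_1'-r_2'|\le|\varphi_1'-\varphi_2'|.$$
All but countably many points of a vertical segment are regular, so this holds for all $\varphi_1,\varphi_2$. A self-map of a compact interval that does not decrease distances is an isometry. Hence $h(r,\varphi)=(f(r),\pm\varphi)$.

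Since $h$ preserves area and takes increasing singular curves to increasing ones, $f'=\pm1$ with the same sign. The signs agree on all components, because both maps $T_i$ preserve orientation. After a reflection and a choice of origins, $T_1=T_2$ in coordinates. Writing $T(r,\varphi)=(r_1,\varphi_1)$, we have
$$\frac{\partial r_1}{\partial\varphi}=-\frac{\tau}{\cos\varphi_1},\qquad \frac{\partial r_1}{\partial r}=-\frac{\tau\kappa+\cos\varphi}{\cos\varphi_1}.$$
So $\tau$ and $\kappa$ agree in the two tables.

A rigid motion matching one parametrised lifted scatterer therefore matches every scatterer visible from it. The visibility graph is connected, so the motion matches all scatterers. It covers $h$, so it also matches the lattices. ∎

## 5. Hölder continuity

**Proposition 6.** *There is $A\ge1$ such that $c|x-y|^A\le|hx-hy|\le C|x-y|^{1/A}$.*

*Proof.* Let $\mathcal U$ be the family of unstable curves in $M_1$ whose images are unstable curves. It is closed under subarcs, uniform limits and smooth branches of $T_1$.

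The monotone continuations in (F2) belong to $\mathcal U$. Indeed, each smooth piece maps into increasing singular curves. The image cannot turn back, because the forward endpoint in $\partial X_i$ is strictly monotone along increasing curves, and Lemma 4 preserves the order of endpoints up to reversal. By density, every point lies on a curve of $\mathcal U$ joining the two boundary components.

Put
$$w(t)=\sup\{-\log|hW|:\ W\in\mathcal U,\ |W|\ge e^{-t}\}.$$
This is finite by uniform continuity of $h^{-1}$. Using the curves from $x$ to $\partial M_1$, we obtain
$$\cos\varphi(x)\ge e^{-X}\quad\Longrightarrow\quad-\log\cos\varphi(hx)\le w(X+C)+C.\tag{3}$$

Fix $t_0$, to be chosen below. The constants $c,C$ will not depend on it. Let $|W|=e^{-t}$, with $t$ large in terms of $t_0$. The part of $W$ where $\cos\varphi\circ T_1\ge e^{-t_0}$ is a single arc of continuity, or empty. There are two cases.

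Suppose first that this arc fills so much of $W$ that its image has size at least $e^{-t+c}$. Then (F1) and (3) give
$$-\log|hW|\le w(t-c)+w(t_0+C)+C.\tag{4}$$

Otherwise, a definite fraction of $W$ is an arc of continuity on which $\cos\varphi\circ T_1<e^{-t_0}$. By (F1), $\cos^2\varphi\circ T_1$ is a bi-Lipschitz parameter on that arc. On the half where this parameter is larger, $\cos\varphi\circ T_1\asymp e^{-X}$ for some $t_0\le X\le t/2+C$. The image of that half has size at least $e^{X-t-C}$. Hence
$$-\log|hW|\le w(t-X+C)+w(X+C)+C.\tag{5}$$

Use one constant $C\ge1$ in (4) and (5), and set $t_0=4C$. We claim that $w(t)\le A(t-3C)$ for all $t\ge t_0$, if $A$ is large. On a bounded initial range, this holds by the choice of $A$. Estimate (4) propagates it once $Ac\ge w(t_0+C)+C$. Estimate (5) propagates it because
$$A(t+2C-6C)+C\le A(t-3C).$$
Thus $|hW|\ge c|W|^A$ on $\mathcal U$. The same holds for the analogous family of stable curves.

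Two nearby points are joined by one arc from each family, in one order or the other. Uniform transversality in both tables gives the lower bound. Exchanging the tables gives the upper bound. ∎

Since $h$ preserves $S$, it takes tame points to tame points, with a larger exponent $p$ and a controlled constant. The same holds for the bounds on $K_n$. So Lemma 1 applies in both tables along corresponding orbits.

## 6. The past and the future of a tangency

This section concerns a single table. Fix a tangent arc $I$. Write $a\sim_\pm b$ if $\Gamma_\pm(a)$ and $\Gamma_\pm(b)$ are tame and have forward iterates on a common stable manifold. The numbers of iterates may differ. Write $a\approx b$ if both relations hold.

**Proposition 7.** *For almost every $a$, the $\sim_+$ class of $a$ contains infinitely many $\approx$ classes.*

Each relation is a countable union of graphs of *holonomies*. These are the maps of Lemma 1(c) between pieces of iterates of $\Gamma_\pm$, written in the parameter $s$. We denote them by $F$ for $\sim_+$ and by $G$ for $\sim_-$. They preserve null sets.

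Discard a null set saturated under $\sim_+$. We may then assume that every parameter is generic as in §2.3, and is a density point of each set $\{F=G\}$ containing it. In particular,
$$F(a)=G(a)\quad\Longrightarrow\quad F'(a)=G'(a).\tag{6}$$
For distinct $a\approx b$, let $\eta_\pm(a,b)>0$ be the limit $\eta$ of Lemma 1(b), computed using the parameter $s$ near $a$.

A *cut* of a parametrised unstable curve is a parameter whose future contains a tangency. Its *width* is $|d\theta/ds|^{-1}$, where $\theta$ is the direction of the flight leading to the first tangency. Cuts of $\Gamma_\pm$ are called $\pm$cuts. The next lemma shows that a coincidence $F=G$ forces the two kinds of cuts to match.

**Lemma 8.** *There is $c_*>0$, depending only on the table and $I$, such that the following holds for distinct $a\approx b$.*

1. *We have $c_*\le\eta_+(a,b)/\eta_-(a,b)\le1/c_*$.*
2. *Fix $K$ and $w>0$. Let $\varepsilon_j\to0$ be $K$-good at $a$ for both signs. Let $q_j$ be a $-$cut of width at least $w\varepsilon_j$, with $|q_j-a|\le\varepsilon_j/2$. Then, along a subsequence, there are $+$cuts at $q_j+o(\varepsilon_j)$ of width at least $c_*w\varepsilon_j$.*

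*Proof.* Take $F,G$ with $F(a)=G(a)=b$. Let $\varepsilon=\varepsilon_j$ run through scales that are $K$-good for both signs. Use the coordinates $s=a+\varepsilon t$ and $\tilde s=b+\varepsilon F'(a)\tilde t$. After passing to a subsequence, the rescaled curves of §2.3 converge to curves $\psi_\pm(t)$.

*The smooth part of the holonomy.* Let $n$ be the time attached to $\varepsilon$ for the sign $+$. Discard finitely many initial iterates so that Lemma 1(b) applies. In the rescaled coordinates, write
$$F(t)=R_j^+\big(t+\varepsilon D_j^+(t)\big).$$
Here $R_j^+$ is $\tilde U_n\circ U_n^{-1}$, the vertical projection between the two graphs at time $n$. The term $\varepsilon D_j^+$ is the horizontal displacement along stable manifolds. Since $e_n=O(\varepsilon)$, the function $D_j^+$ is bounded.

The Schwarzian derivative of $U_n=U_0\circ u_0\circ\dots\circ u_{n-1}$ is
$$\mathcal SU_n=\sum_{k<n}(\mathcal Su_k)(r_{k+1})\Big(\frac{dr_{k+1}}{dr_n}\Big)^2+O(\Lambda_n^{-2}).$$
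Compare it with the same sum for $\tilde U_n$. By Lemma 1(b), $u_k$ and $\tilde u_k$ differ in $C^3$ by $O((n-k)^C/\Lambda_k)$. Summing backwards from time $n$ gives the same bound for the difference of the evaluation points, and for the relative difference of the factors $dr_{k+1}/dr_n$. Therefore
$$|\mathcal S\tilde U_n-\mathcal SU_n|\le C\sum_{k<n}\frac{(n-k)^C}{\Lambda_k}\Big(\frac{\Lambda_k}{\Lambda_n}\Big)^2=O(\Lambda_n^{-1})=O(\varepsilon).$$

Thus $R_j^+$ has Schwarzian derivative $O(\varepsilon)$. It is bounded in $C^2$, with derivative bounded away from zero. So it is within $O(\varepsilon)$ of a Möbius map in $C^1$. The same holds for the map $R_j^-$ associated with $G$.

*Comparison of the holonomies.* The equality $F=G$ holds on sets that become dense in $(-1,1)$. So the two Möbius maps differ by $O(\varepsilon)$ at three separated points, and hence by $O(\varepsilon)$ in $C^1$. It follows that
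$$(R_j^-)^{-1}R_j^+=\mathrm{id}+\varepsilon L_j,$$
with $L_j$ bounded in $C^1$. On the coincidence set, $D_j^--D_j^+=L_j+o(1)$.

Pass to a subsequence on which $L_j$ converges and $e_n/\varepsilon\to e_+$. Define $e_-$ likewise. Lemma 1(b) gives $|\Omega(\psi_\pm',e_\pm\partial_\varphi)|=\eta_\pm$. If $t$ is not a cut of $\psi_\pm$, define $D_\pm(t)$ by requiring
$$\xi=D_\pm\psi_\pm'+e_\pm\partial_\varphi$$
to have the stable direction at $\psi_\pm(t)$.

The stable direction is continuous at points with regular future. So $D_j^\pm(t_j)\to D_\pm(t)$ whenever $t_j\to t$. Consequently:
$$D_--D_+\ \text{ agrees with a continuous function outside a countable set.}\tag{7}$$

*The jumps.* The oscillation of $D_\pm$ vanishes at parameters that are not cuts. We claim that at a cut of width $w$ it is comparable to $\eta_\pm w^2$, with constants depending only on the table.

Transport $\psi_\pm'$ and $\xi$ to the point $\tau_{\min}/2$ before the first tangency. Use transverse displacement and angle as coordinates. Up to sign, $\psi_\pm'$ becomes $w^{-1}(R,1)$, where $R\asymp1$ is the radius of the beam. A stable vector focusing at distance $l$ ahead is proportional to $(l,-1)$. Invariance of $\Omega$ gives
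$$\xi=\pm\frac{\eta_\pm w}{R+l}\,(l,-1).$$
So two limiting focusing distances $l_1,l_2$ give values of $D_\pm$ differing by
$$\eta_\pm w^2\,\Big|\frac1{R+l_1}-\frac1{R+l_2}\Big|.$$
On the side that hits the scatterer, $l\to\tau_{\min}/2$. On the side that misses it, the focus lies beyond the next collision, so $\liminf l\ge3\tau_{\min}/2$. This proves the claim.

By (7), $\psi_+$ and $\psi_-$ have the same cuts in $(-1,1)$, and their widths satisfy
$$\eta_+w_+^2\asymp\eta_-w_-^2.\tag{8}$$

*Conclusion.* By transversality, a cut persists under perturbation of the curve, with nearly the same width. Conversely, a limit of cuts of width at least $w$ is a cut of width at least $w$, since these tangencies occur within a bounded number of collisions.

Choose $K$, independently of $a,b$, so that good scales have lower density greater than $1/2$ for each sign. Common good scales then exist. Every unstable curve has an interior cut, since it cannot expand forever without being cut. By compactness, each limit curve has a cut of width at least $c$, and all its widths are at most $C$. Now (8) gives assertion 1.

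For arbitrary $K$, assertion 1 and (8) give $w_+\asymp w_-$, with constants independent of $K$. This gives assertion 2. ∎

*Proof of Proposition 7.* Suppose a $\sim_+$ class consists of $N<\infty$ classes of $\approx$. We will use (2) to produce cuts that do not match.

Fix a compact set $E_0\subset\operatorname{int}I$ of positive measure on which both $\Gamma_\pm$ are $K_0$-tame. Let $d$ be a small rational number. Below, $c$ and $C$ depend only on the table, $I$ and $E_0$.

*Step 1: near misses in the future.* Apply Lemma 2 to the pairs $s,\tilde s\in E_0$ with $d/2<\tilde s-s<d$. Let $B_d$ be the set of collisions just before the resulting near misses. These pairs have measure at least $cd$, and the holonomies involved have bounded Jacobians. Hence $\mu(B_d)\ge cd$.

For $a$ in our class, the orbit of $\Gamma_+(a)$ is asymptotic to a generic orbit. Call $n$ an *event* if that generic orbit is in $B_d$ at time $n$. Events have frequency at least $cd$. At every large event:

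- $K_n\le C$, and the next flight misses $O$ by a distance comparable to $d$;
- $T^{n+1}\Gamma_+(a)$ lies within $Cd$ of $\Gamma_+(b_n)$ on its stable manifold, for some $b_n\in E_0$.

One $\approx$ class contains $b_n$ for a set of events of upper frequency at least $cd/N$. Replace $a$ by a member of that class, which only shifts the times, and keep these events. We have $b_n\ne a$ for large $n$, since a generic orbit is not asymptotically periodic.

*Step 2: the past makes the same near passage.* Fix such an event. Put $b=b_n$ and $\varepsilon=1/\Lambda_n^+$, where $\Lambda^\pm$ are the expansions of $\Gamma_\pm$ at $a$. Take $F,G$ with $F(b)=G(b)=a$. Lemma 1(b), Lemma 8 and (6) give
$$\eta_-(b,a)\le C\eta_+(b,a)\le Cd,\qquad G'(b)=F'(b),\qquad |F'(b)|\asymp\varepsilon.$$

For some $m$ and all large $k$, the point $T^{m+k}\Gamma_-(a)$ lies on the stable manifold of $T^k\Gamma_-(b)$. By Lemma 1(b), the bound on $\eta_-$ places it in the image of the stable arc of radius $Cd$ about $\Gamma_-(b)$. So $T^m\Gamma_-(a)$ lies on that arc, and $\Lambda_m^-\asymp1/\varepsilon$.

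The trajectory arriving at this point has just missed $O$ by at most $Cd$, or has just hit it at an angle $\vartheta\le C\sqrt d$ with the tangent. Let $m_0\in\{m-1,m-2\}$ be the time of the collision before this passage. That collision lies in a strip of width $Cd$ about the stable curve of collisions whose flights are the lines $-z(s)$.

*Step 3: control of the earlier past.* Foliate this strip by parallel stable curves and apply (F3) in reversed time. The points of the strip whose past is not $K$-tame have measure at most $CdK^{-\gamma}$.

Since $\Lambda_m^-\asymp\Lambda_n^+$, the map $n\mapsto m_0$ is at most $C$-to-one, and $m_0/n\to1$. Choose $K$ large in terms of $N$, independently of $d$. Then a set of events of positive upper frequency satisfies $K_{m_0}\le2K$ along $\Gamma_-(a)$. Keep only these events.

*Step 4: the cuts are on opposite sides.* Orient the parameter near $a$ so that $F'(b)=G'(b)>0$. Take $d$ small compared with $\rho(2K)$.

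The window at time $m_0$ then contains a line tangent to $O$. This gives a $-$cut $q$. A divergent beam that narrowly misses $O$, or glances off it, reaches tangency when its outgoing ray turns towards $O$. By (2), this happens for $q<a$.

In the case of a miss, $a-q\le Cd\varepsilon$, and the width is comparable to $\varepsilon$. In the case of a hit, $\Lambda_{m_0}^-\asymp\vartheta/\varepsilon$, and the distance to tangency is comparable to $\vartheta^2$. Then $a-q\asymp\vartheta\varepsilon$, and the width is comparable to $\varepsilon/\vartheta$. In both cases,
$$a-C\sqrt d\,\varepsilon\le q<a,\qquad \operatorname{width}(q)\ge c\varepsilon.\tag{9}$$

For the future, (2) puts the tangency with $O$ on the positive side of $a$, at distance comparable to $d\varepsilon$. Hence all parameters in
$$[\,a-2C\sqrt d\,\varepsilon,\ a+cd\varepsilon\,]$$
stay in the window at time $n$ and miss $O$. They then follow the $K_0$-tame orbit of $\Gamma_+(b)$ for a number of collisions tending to infinity as $d\to0$. So every $+$cut in this interval has width at most $o_d(1)\,\varepsilon$.

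Fix $d$ small enough. The values $\log(1/\varepsilon)$ of the remaining events are uniformly separated and have positive upper density. For a large $K'$, infinitely many of them therefore have a scale in $[\varepsilon,2\varepsilon]$ that is $K'$-good for both signs. Lemma 8 and (9) give $+$cuts in the last interval of width at least $c\varepsilon$, with $c$ independent of $d$ and $K'$. This is a contradiction. ∎

## 7. A conjugacy preserves the measure

**Proposition 9.** *Every topological conjugacy satisfies $h_*\mu_1=\mu_2$.*

*Proof.* Let $\chi_1$ and $\chi_2$ be the positive Lyapunov exponents of $\mu_1$ and $h_*\mu_1$. By Proposition 6, $\chi_2$ is finite. Put $\sigma=\chi_2/\chi_1$. The measure $h_*\mu_1$ has entropy $\chi_1$, so by (F4) it suffices to prove $\sigma\le1$.

We use arcs of iterates of $\Gamma_\pm$. Their $h$-images are arcs of the same kind in $M_2$, so they are smooth. For such an arc with base point $x$, put
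$$v_1(y)=r(y)-r(x),\qquad v_2(y)=r(hy)-r(hx).$$
Decrease $\rho(K)$ so that windows at good times map into windows of the second table.

*Step 1: two local estimates.* A *link* from $(W,x)$ to $(\tilde W,\tilde x)$ consists of numbers $\beta_1,\beta_2$ and an assignment $y\mapsto\tilde y$, defined for all $y\in W$ near $x$, such that
$$\tilde v_i(\tilde y)=\beta_iv_i(y)\big(1+O(|v_1(y)|^\alpha)\big),\qquad i=1,2.\tag{10}$$
We take $\alpha=1/(16A^3)$. Links compose. Smooth branches of the dynamics give links, by Proposition 6.

A holonomy at a tame point also gives a link, with $\beta_1$ equal to its derivative. To see this, put $v=|v_1(y)|$ and $\theta=1/(8A^2)$. Take the last $n$ with $\Lambda_nv\le v^\theta$. Define $\tilde y$ by vertical projection at time $n$.

For small $v$, the quantities in (1) satisfy $v^{2\theta}\le\ell\le v^\theta$ and $d+\Lambda_n^{-1}\le v^{1/2}$. In the second table, Proposition 6 gives
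$$cv^{1/(4A)}\le\ell\le Cv^{\theta/A},\qquad d+\Lambda_n^{-1}\le Cv^{1/(2A)}.$$
Since $n=O(\log(1/v))$, formula (1) gives (10) in both tables. The constants depend only on tameness and on bounds for the curves.

Repeating this choice of $n$ with arbitrarily small $\theta$ gives a second estimate:
$$|v_2(y)|=|v_1(y)|^{\sigma+o(1)}\qquad(y\to x).\tag{11}$$
It holds uniformly over uniformly tame base points at which $n^{-1}\log\Lambda_n\to\chi_i$ uniformly in both tables.

*Step 2: maps close to the identity without fixed points.* Fix a large $N$. By Proposition 7, there are a compact set $E$ of positive measure and holonomies $F_1,\dots,F_N$ on $E$ such that the points $F_i(s)$ are pairwise inequivalent under $\sim_-$.

Take a generic density point $s_0$ of $E$. Fix $K$, independently of $N$, so that good scales have lower density at least $3/4$. There are arbitrarily small $\varepsilon$ for which at least $N/2$ of the scales $\varepsilon|F_i'(s_0)|$ are $K$-good for $\Gamma_-$ at $F_i(s_0)$. For these indices, with corresponding times $m_i$, put
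$$\psi_i(t)=T_1^{m_i}\Gamma_-\big(F_i(s_0)+\varepsilon F_i'(s_0)t\big),\qquad \Phi_i(t)=T_1^{m_i}\Gamma_-\big(F_i(s_0+\varepsilon t)\big).$$
As $\varepsilon\to0$, we have $\Phi_i(t)=\psi_i(t+o(1))$. Moreover, the image of $\Phi_i$ covers all but $o(1)$ of $\psi_i[-\frac12,\frac12]$.

Let $N\to\infty$, choosing $\varepsilon$ sufficiently small for each $N$. The curves $\psi_i$ lie in a fixed compact family. Along a subsequence, we can therefore choose $i\ne j$ so that $\psi_i$ and $\psi_j$ converge to the same curve $\psi_\infty$.

By (F3) and Egorov's theorem, $\psi_\infty(-\frac12,\frac12)$ contains a compact set of positive length on which tameness and the convergence of both exponents are uniform. For large $N$, the stable manifolds of this set cross $\psi_i$ and $\psi_j$. Let $H$ be the holonomy from $\psi_i$ to $\psi_j$ along them. Define a partial map of $W=\psi_i$ by
$$g=\Phi_i\circ\Phi_j^{-1}\circ H.$$
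Work in the coordinate $r$ on $W$, and put $\Delta=g-\mathrm{id}$. The following hold, with constants independent of $N$.

- The domain $Z$ of $g$ has length at least $c$, and $\sup_Z|\Delta|\to0$.
- $\Delta$ never vanishes. Otherwise $F_i(s)\sim_-F_j(s)$ for some $s\in E$.
- For $x,y\in Z$, we have $\Delta(y)=\Delta(x)+\Delta'(x)(y-x)+O(|y-x|^{1+\alpha})$.
- At each $x\in Z$, estimate (11) holds, and there is a link from $(W,x)$ to $(W,gx)$ with $\beta_1=g'(x)$.

The constants of $F_iF_j^{-1}$ do depend on $N$. However, that map is used only at scale $\varepsilon$, so its errors carry an extra factor $O_N(\varepsilon^\alpha)$. Our choice of $\varepsilon$ absorbs this dependence.

*Step 3: an approximate translation.* We claim that for large $N$ some $x\in Z$ satisfies
$$|\Delta'(x)|\le|\Delta(x)|^{\alpha/4}.\tag{12}$$
Consider the points violating (12) with $\zeta/2<|\Delta|\le\zeta$. By the Taylor estimate, any two of them within distance $c\zeta^{1/4}$ are within distance $C\zeta^{1-\alpha/4}$. So they have total length at most $C\zeta^{1/2}$. The sum over dyadic $\zeta\le2\sup|\Delta|$ tends to zero. Since $\Delta$ never vanishes and $Z$ has length at least $c$, the claim follows.

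*Step 4: iteration.* Take $x$ satisfying (12), and put
$$\zeta_1=|v_1(gx)|,\qquad\zeta_2=|v_2(gx)|,\qquad J=\lfloor\zeta_1^{-\alpha/4}\rfloor.$$
Then $\zeta_1\to0$ as $N\to\infty$. Orient both curves so that $v_i(gx)>0$. Iterate the link at $x$, setting $y_0=x$ and $y_{k+1}=\tilde y_k$. By (10),
$$v_i(y_{k+1})=\zeta_i+\beta_iv_i(y_k)\big(1+O(v_1(y_k)^\alpha)\big).$$
Since $|\beta_1-1|\le1/J$, induction gives $v_1(y_k)\asymp k\zeta_1$ for $1\le k\le J$. All the relative errors are $O(J^{-2})$. Also $\beta_2>0$, because $h$ is monotone on $W$.

If $\beta_2>1+J^{-1/2}$, then
$$v_2(y_J)\ge\zeta_2e^{\sqrt J/2}\ge c\zeta_1^Ae^{\sqrt J/2}.$$
The right side tends to infinity, which is impossible. So $\beta_2\le1+J^{-1/2}$ for large $N$. For $k=\lfloor\sqrt J\rfloor$ we then have $v_2(y_k)\le Ck\zeta_2$. By (11),
$$(k\zeta_1)^{\sigma+o(1)}\le Ck\,\zeta_1^{\sigma+o(1)}.$$
Since $k\asymp\zeta_1^{-\alpha/8}$, this forces $\sigma\le1$. ∎

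## 8. Proofs of the main results

*Proof of the Theorem.* Propositions 9 and 5 give (B). Proposition 3 and (B) give (A), because the conjugacy preserves itineraries. If the lattices and bases coincide, the similarity commutes with the lattice translations, so it is a translation. ∎

*Proof of the Corollary.* In each case we recover the language. A word of the language is realised on a nonempty open subset of $M$. It therefore occurs along every dense orbit, which settles case 3.

Periodic points are dense [BSC], so such a word also occurs along infinitely many periodic orbits. Conversely, a word realised by a segment with at most one tangency belongs to the language, by perturbation. By (F2), a word outside the language can occur along only finitely many orbits. Distinct orbits have distinct itineraries, by (F5).

So in cases 1 and 2, the language consists exactly of the words that occur in infinitely many of the given itineraries, counted modulo shift. ∎

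## References

[BD] V. Baladi, M. Demers, *Thermodynamic formalism for dispersing billiards*, J. Mod. Dyn. 18 (2022).

[BSC] L. Bunimovich, Ya. Sinai, N. Chernov, *Markov partitions for two-dimensional hyperbolic billiards*, Russian Math. Surveys 45 (1990).

[BT] J. Bobok, S. Troubetzkoy, *Does a billiard orbit determine its (polygonal) table?*, Fund. Math. 212 (2011).

[C] N. Chernov, *Sinai billiards under small external forces*, Ann. Henri Poincaré 2 (2001).

[CM] N. Chernov, R. Markarian, *Chaotic Billiards*, Math. Surveys Monogr. 127, AMS, 2006.

[DELS] M. Duchin, V. Erlandsson, C. Leininger, C. Sadanand, *You can hear the shape of a billiard table: symbolic dynamics and rigidity for flat surfaces*, Comment. Math. Helv. 96 (2021).

[DKL] J. De Simoi, V. Kaloshin, M. Leguil, *Marked length spectral determination of analytic chaotic billiards with axial symmetries*, Invent. Math. 233 (2023).

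[FL] D. Finamore, M. Leguil, *A CAT(0)-approach to the marked length spectral rigidity of Sinai billiards*, arXiv:2510.18983.

[FlL] A. Florio, M. Leguil, *Smooth conjugacy classes of 3D Axiom A flows*, arXiv:2010.04120.

[H] K. T. Hansen, *Symbolic dynamics I. Finite dispersive billiards*, Nonlinearity 6 (1993).

[KaS] V. Kaloshin, A. Sorrentino, *On conjugacy of convex billiards*, arXiv:1203.1274.

[KS] A. Katok, J.-M. Strelcyn, *Invariant Manifolds, Entropy and Billiards; Smooth Maps with Singularities*, Lecture Notes in Math. 1222, Springer, 1986.

[N] I. Nakai, *Separatrices for non solvable dynamics on $\mathbb C,0$*, Ann. Inst. Fourier 44 (1994).

[O] J.-P. Otal, *Le spectre marqué des longueurs des surfaces à courbure négative*, Ann. of Math. 131 (1990).
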